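\documentclass[a4paper,USenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\title{Centerpoints in Linear Time in Every Fixed Dimension}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Centerpoints in Linear Time in Every Fixed Dimension}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Computational geometry}
\keywords{centerpoint, Tukey depth, Tverberg point, prune and search}

\usepackage{mathtools,amsmath,amsthm,amssymb,xspace}

\newtheorem*{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\newcommand{\CP}{\textup{\textsc{Centerpoint}}\xspace}
\newcommand{\BD}{\textup{$\beta$-\textsc{Depth}}\xspace}
\newcommand{\TT}{\textup{\textsc{TverbergTest}}\xspace}
\newcommand{\AD}{\textup{\textsc{AffineDegeneracy}}\xspace}
\newcommand{\NM}{\textup{\textsc{NumericalMatching}}\xspace}

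\begin{document}

\maketitle

\begin{abstract}
We give a deterministic algorithm that computes an exact centerpoint of $n$ points in $\R^d$ in time $d^{O(d)}n$. Linear time has been known in the plane since 1994. For $d\geq 3$, the best previous bound that we know of is Chan's $O(n^{d-1})$ from 2004. The algorithm deletes small groups of points whose contributions to a halfspace count cancel: either a sample of constant size already yields a centerpoint, or most of the input splits into groups that can be cancelled. Gadgets from a recent hardness proof by Munteanu, Omlor, and Phillips give two complementary results. Deciding whether some point has depth $\beta n$ is as hard as Affine Degeneracy testing in dimension $d-1$ for every rational $\beta\in(\frac1{d+1},1)$. Recognizing a Tverberg point is NP-complete in every fixed dimension $d\geq3$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

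\subparagraph{Centerpoints.}
The centerpoint is the standard extension of the median to higher dimensions. Let $P$ be a multiset of $n$ points in $\R^d$, where $d\geq2$, and write $k=d+1$ throughout. The \emph{(Tukey) depth} of $c\in\R^d$ is the least number of points of $P$ in a halfspace that contains $c$. Since $P$ is finite, open and closed halfspaces give the same value. A \emph{centerpoint} is a point of depth at least $n/k$. One always exists, and the fraction $1/k$ cannot be improved~\cite{Rado46}. For a halfspace $H$ define
\[
\phi_P(H)=k\,|H\cap P|-|P|,
\]
and call $H$ \emph{light} for $P$ if $\phi_P(H)<0$. The centerpoints are then the points that lie in no light halfspace. We study the following problems.
\begin{itemize}
\item \CP: Given $P$, find a centerpoint of $P$.
\item \BD: Given $P$, find a point of depth at least $\beta n$, or report that there is none.
\item \TT: Given $P$ with $n=kr$ and a point $c$, decide whether $c$ is a \emph{Tverberg point}, that is, whether $P$ splits into $r$ parts whose convex hulls all contain $c$.
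\end{itemize}

A median can be found in linear time~\cite{BFPRT73}, and Jadhav and Mukhopadhyay~\cite{JM94} achieved the same for a centerpoint in the plane. Whether this is possible for $d\geq3$ is a long-standing question. To our knowledge, the fastest exact method so far solves the harder problem of finding a deepest point, in expected time $O(n^{d-1})$~\cite{Chan04,CHJ22}. Sampling gives depth $(1/k-\alpha)n$ in linear time for every constant $\alpha>0$~\cite{Matousek95}, but an exact answer needs $\alpha$ of order $1/n$.

\subparagraph{Hardness by Cancellation.}
There is a reason to expect that the exact problem is difficult. Evaluating the depth of a given point in $\R^d$ amounts to finding a linear classifier with the fewest mistakes in $\R^{d-1}$. Munteanu, Omlor, and Phillips~\cite{MOP26} relate that task to the first of the two problems below.

In the \underline{\AD problem} in dimension $d$, the input is a list of points of $\Z^d$, and the question is whether some hyperplane passes through $d+1$ of them. On $n$ points it requires $\Omega(n^d)$ sidedness queries~\cite{ES95}.

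The reduction in~\cite{MOP26} replaces each point by a red and a blue copy, shifted by a tiny amount in opposite directions. The two copies cancel in the count of a halfspace unless its boundary passes between them. Integrality then shows that passing through $d+1$ such gaps forces an exact degeneracy. A second reduction in~\cite{MOP26}, which extends one in~\cite{GO95}, first places numbers on parallel lines, so that a hyperplane evaluates their sum. We will apply it to the following problem.

In the \underline{\NM problem}, the input consists of three lists of $r$ integers each, with total sum $0$. The question is whether they can be arranged into $r$ triples of sum $0$, each with one entry from every list. This problem is NP-complete~\cite[Problem SP16]{GJ79}.

\subsection{Our Results}
Our algorithm works in the real RAM, is deterministic, and needs no general position assumption. In this overview $d$ is a constant. The precise statements are in \Cref{sec:formal}.

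\subparagraph{Finding a Centerpoint.}
Our main result answers the question above in every dimension.

\begin{theorem}[informal version of \Cref{thm:main}]
\CP can be solved in time $O(n)$.
\end{theorem}

The hidden factor is $d^{O(d)}$, so the problem is also fixed-parameter tractable in the dimension. The algorithm does not produce a Tverberg partition, and we leave open whether the dependence on $d$ can be made polynomial.

\subparagraph{Finding Deeper Points.}
The main result solves \BD in linear time for $\beta\leq1/k$. Degeneracy testing appears immediately above this threshold.

\begin{theorem}[informal version of \Cref{thm:threshold}]
For every fixed rational $\beta\in(1/k,1)$, \AD in dimension $d-1$ reduces in linear time to \BD in dimension $d$.
\end{theorem}

The link between deepest points and degeneracy testing is known, and it is the reason why the algorithm of~\cite{Chan04} is believed to be optimal. The theorem locates the depth at which this obstacle begins. We state a reduction and assume no conjecture, as the recent refutation of the $3$-\textsc{Sum} conjecture~\cite{AV26} calls for some caution.

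\subparagraph{Recognizing Tverberg Points.}
Tverberg points always exist~\cite{Tverberg66}, and they are centerpoints. In the plane the two notions coincide for $n=3r$~\cite{Birch59}, so \TT takes polynomial time. It is NP-complete when $d$ is part of the input~\cite{Teng91}. To our knowledge its complexity for fixed $d\geq3$ was open, cf.~\cite{ASW08}.

\begin{theorem}[informal version of \Cref{thm:tverberg}]
\TT is NP-complete for every fixed $d\geq3$.
\end{theorem}

\subsubsection{Technical Overview}

\paragraph*{Cancellation as an Algorithm}
We look for groups that cancel in a given input and delete them. They resemble the pairs in the reduction of~\cite{MOP26}, which cancel for almost all halfspaces. The function $\phi$ is additive over the points, and a group $\sigma$ of $k$ points has $\phi_\sigma(H)\geq0$ as soon as $H$ meets $\sigma$. So a light halfspace that meets $\sigma$ stays light when $\sigma$ is deleted. No group meets all halfspaces, and we have to identify the halfspaces that matter.

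Take a sample of constant size and forbid every halfspace that looks nearly light on the sample. A point that avoids all forbidden halfspaces is an exact centerpoint. If there is no such point, Helly's theorem gives $k$ halfspaces that cover $\R^d$ and contain hardly more than $n/k$ points each. We call this a \emph{tight cover}. It divides almost all of $P$ into $k$ clusters.

The main step shows that tight covers are rigid. All of them define nearly the same clusters. Moreover, we can trim each cluster so that every halfspace of every tight cover contains one of the trimmed clusters \emph{entirely}. Both statements come from one observation: in suitable barycentric coordinates $\lambda$, a cover assigns a point $x$ to the index $i$ that maximizes $\lambda_i(x)/w_i$, for some positive weights $w_i$. Hence the points that can move from cluster $i$ to cluster $j$ come first in a fixed linear order, and selection finds them. Taking one point from each trimmed cluster gives groups that meet all these halfspaces. We delete four fifths of the points in this way and repeat.

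A centerpoint of the remaining points need not be a centerpoint of $P$, because a halfspace that belongs to no tight cover may miss the deleted groups. However, such halfspaces can be forbidden at no cost, since they never help to cover $\R^d$. One final linear program with $O(n)$ constraints finds a point that respects all rounds at once. At no stage do we evaluate the exact depth of a point.

\paragraph*{Cancellation as a Reduction}
For \BD we use the shifted pairs of~\cite{MOP26}, placed on opposite sides of the origin. Copies of the origin and of the vertices of a simplex make the origin the only candidate and set the threshold to $\beta n$. For \TT we put $d$ lists of numbers on $d$ parallel lines around the origin, as in~\cite{MOP26}, and shift them slightly to one side. Each part of a Tverberg partition must then select numbers whose sum is at most $0$. As the total is $0$, all sums vanish.

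\subsection{Implications Beyond Data Depth}
In several settings the exact fraction $1/(d+1)$ is the quantity of interest. We again take $d$ to be a constant.
\begin{itemize}
\item \textbf{fault tolerance:} $n\geq(d+1)t+1$ reported vectors, of which $t$ are corrupted.\\
Protocols for Byzantine vector agreement~\cite{MHVG15} need a point in the convex hull of the uncorrupted vectors, without knowing which ones these are. A centerpoint has depth at least $t+1$ and so has this property. It can now be found in linear time, even at the smallest $n$ for which such a point is guaranteed to exist.
\item \textbf{voting:} $n$ voters who prefer proposals closer to their ideal points in $\R^d$.\\
No alternative is strictly preferred to a centerpoint of the ideal points by more than $dn/(d+1)$ voters. So an equilibrium for the majority threshold of Greenberg~\cite{Greenberg79} can be found in linear time for these preferences.
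\end{itemize}

\subsection{Additional Related Work}
\subparagraph{Exact Centerpoints.}
Early algorithms took near-linear time in the plane and near-quadratic time in $\R^3$~\cite{CSY87,NS90}. The closest predecessor of our algorithm is the planar one of Jadhav and Mukhopadhyay~\cite{JM94}, and the idea of pruning small groups of points is theirs. They delete triples, or replace quadruples by their Radon points, so that every centerpoint of the smaller set is a centerpoint of the original set. We give up this invariant and repair the answer at the end.

\subparagraph{Approximate Centerpoints.}
Clarkson et al.~\cite{CEMST96} reach depth $\Omega(n/d^2)$ in randomized time polynomial in $d$, and Cherapanamjeri~\cite{Cherapanamjeri24} reaches $\Omega(n/d)$. Mulzer and Werner~\cite{MW13} obtain depth $\Omega(n/d^3)$, certified by a partition, in deterministic time $d^{O(\log d)}n$. These methods depend on $d$ more mildly than ours, but they do not guarantee depth $n/(d+1)$.

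\subparagraph{Nearly Extremal Measures.}
Magazinov and P\'or~\cite{MP18} studied measures whose maximum depth is close to $1/(d+1)$, in order to find deep lines. They showed that different covers by $d+1$ halfspaces of small mass through a common point define matching families of cones. \Cref{lem:unique} is a version of that statement which needs no common point. Our algorithm depends on the further step from approximate agreement to exact containment in \Cref{lem:groups}.

\section{Finding and Recognizing Deep Points}\label{sec:formal}

\subsection{Centerpoints in Linear Time}\label{sec:algorithm}
We first collect the standard tools, then analyze tight covers, and finally give the algorithm.

\subsubsection{Preliminaries and Review of Convexity}
Let $[k]=\{1,\ldots,k\}$. Cardinalities count multiplicities. Within \Cref{sec:algorithm}, a \emph{halfspace} is a set $\{f>0\}$ for an affine function $f\colon\R^d\to\R$. We allow constant functions, so $\emptyset$ and $\R^d$ are halfspaces. A halfspace that meets $\conv(X)$ also meets $X$.

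A \emph{cover} is a tuple $f=(f_1,\ldots,f_k)$ of affine functions with $f_1+\dots+f_k\equiv1$. Its halfspaces $\{f_i>0\}$ cover $\R^d$. A nonempty $A\subseteq P$ is an \emph{$\alpha$-approximation} of $P$ if the fractions $|H\cap A|/|A|$ and $|H\cap P|/|P|$ differ by at most $\alpha$ for every halfspace $H$.

\begin{fact}
The following tasks can be performed deterministically.
\begin{enumerate}
\item\label{F:traces} Given $s\geq1$ points $Q$, list the at most $(s+1)^k$ sets $Q\cap H$, where $H$ is a halfspace, in time $(ds)^{O(d)}$.
\item\label{F:approx} Given $n\geq1$ points and $\alpha\geq d^{-O(1)}$, find an $\alpha$-approximation of size $d^{O(1)}$ in time $d^{O(d)}n$.
\item\label{F:helly} Given $N\geq1$ polytopes, each as the convex hull of at most $s$ points, find in time $(ds)^{O(d)}N$ either a common point, or a cover $f$ such that each $f_i$ is nonpositive on one of the polytopes.
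\item\label{F:deep} Given $n\geq1$ points, find a point of depth at least $n/(2k)$ in time $d^{O(d)}n$.
\end{enumerate}
\end{fact}
\begin{proof}
Chazelle and Matou\v sek~\cite{CM96} prove Fact~\ref{F:approx}, and they solve linear programs with $O(d)$ variables and $M$ constraints in deterministic time $d^{O(d)}M$.

The count in Fact~\ref{F:traces} is the Sauer--Shelah bound for VC-dimension $k$. To list the sets, insert the points one at a time, and test both extensions of each current set by linear programming.

For Fact~\ref{F:helly}, describe each polytope by inequalities $h\leq0$ with $h$ affine. To do so, compute its affine hull and try all subsets of at most $d$ points as facets. If the combined system is feasible, linear programming gives a common point. Otherwise, by Helly's theorem, some $k$ or fewer of the inequalities are already infeasible. While there are more than $k$ inequalities, split them into $k+1$ nearly equal blocks and drop a block whose removal keeps the system infeasible. The size decreases geometrically, so this costs only a factor $O(k^2)$ in time. For the remaining inequalities $h_i\leq0$, Farkas' lemma gives multipliers $\mu_i\geq0$ with $\sum_i\mu_ih_i\equiv1$, and one more linear program finds them. Set $f_i=\mu_ih_i$, and pad with zero functions if necessary.

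For Fact~\ref{F:deep}, take a $\frac1{2k}$-approximation $A$. Any $k$ of the sets $A\setminus H$, with $H$ light for $A$, share a point. By Helly's theorem the convex hulls of all these sets share a point $z$, which we find by Facts~\ref{F:traces} and~\ref{F:helly}. A halfspace containing $z$ is not light for $A$, so it contains at least $(\frac1k-\frac1{2k})n$ input points.
\end{proof}

\subsubsection{Rigidity of Tight Covers}
Fix the constants
\[
\eta=\frac1{20k^3}\qquad\text{and}\qquad\eps=k\eta=\frac1{20k^2}.
\]
Let $P$ consist of $n\geq1$ points. A cover $f$ is \emph{tight} for $P$ if each of its halfspaces contains at most $(1/k+\eta)n$ points of $P$. The \emph{private regions} of a cover are the pairwise disjoint sets
\[
C_i(f)=\{x\in\R^d\mid f_j(x)\leq0\text{ for all }j\neq i\},\qquad i\in[k].
\]
For $I\subseteq[k]$ write $C_I(f)=\bigcup_{i\in I}C_i(f)$.

Suppose that $f$ is tight. Its $k$ halfspaces contain at most $n+\eps n$ points in total, counted with repetition. Every point is counted at least once, and a point outside the private regions at least twice. Therefore
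\begin{equation}\label{eq:shared}
|P\setminus C_{[k]}(f)|\leq\eps n.
\end{equation}
Furthermore, for every $I\subseteq[k]$,
\begin{equation}\label{eq:sizes}
\left(\frac{|I|}k-2\eps\right)n\;\leq\;|P\cap C_I(f)|\;\leq\;\left(\frac{|I|}k+\eps\right)n.
\end{equation}
The upper bound holds because $C_i(f)\subseteq\{f_i>0\}$. The lower bound follows from \Cref{eq:shared} and the upper bound for $[k]\setminus I$.

Our first lemma describes a cover in barycentric coordinates. Its proof uses the standard fact that a diagonally dominant matrix with nonpositive off-diagonal entries has a nonnegative inverse.

\begin{lemma}\label{lem:weights}
Let $f$ be a cover, and let $z_i\in C_i(f)$ for $i\in[k]$. Then $z_1,\ldots,z_k$ are affinely independent. Let $\lambda_1(x),\ldots,\lambda_k(x)$ be the barycentric coordinates of $x$ with respect to these points. There are weights $w_1,\ldots,w_k>0$ such that for every $x\in\R^d$:
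\begin{enumerate}
\item[(i)] if $i$ maximizes $\lambda_i(x)/w_i$, then $f_i(x)>0$, and
\item[(ii)] if $x\in C_i(f)$, then $i$ is the only maximizer, and $\lambda_i(x)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the $k\times k$ matrix with $F_{ij}=f_i(z_j)$. Its off-diagonal entries are nonpositive and its columns sum to $1$, so $F_{jj}\geq1$. Write $F=(\mathrm{Id}-E)D$, where $D$ is the diagonal part of $F$. The matrix $E$ is nonnegative, and its $j$-th column sums to $1-1/F_{jj}<1$. Hence $F$ is invertible, and $F^{-1}=D^{-1}\sum_{t\geq0}E^t$ is nonnegative with a positive diagonal. An affine dependence among the $z_j$ would lie in the kernel of $F$, so there is none. Set $w=F^{-1}\mathbf 1$, where $\mathbf 1$ is the all-ones vector. All entries of $w$ are positive.

Let $i$ attain the maximum $\theta=\max_j\lambda_j(x)/w_j$. The coordinates sum to $1$, so $\theta>0$. We have $\lambda_i(x)=\theta w_i$, while for $j\neq i$ we have $\lambda_j(x)\leq\theta w_j$ and $F_{ij}\leq0$. Thus
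\[
f_i(x)=\sum_jF_{ij}\lambda_j(x)\geq\theta\sum_jF_{ij}w_j=\theta>0.
\]
This proves (i). If $x\in C_i(f)$, then (i) excludes every maximizer other than $i$, and $\lambda_i(x)=\theta w_i>0$. This proves (ii).
\end{proof}

Next we show that any two tight covers divide $P$ in almost the same way.

\begin{lemma}\label{lem:unique}
Let $f$ and $g$ be tight covers for $P$. The functions of $g$ can be reordered so that
\begin{equation}\label{eq:aligned}
\bigl|P\cap\bigl(C_i(f)\setminus C_i(g)\bigr)\bigr|\leq4\eps n\qquad\text{for all }i\in[k].
\end{equation}
\end{lemma}
\begin{proof}
Form a bipartite graph on two copies of $[k]$ by joining $i$ to $j$ whenever $C_i(f)\cap C_j(g)\neq\emptyset$.

\subparagraph*{Finding a Matching.}
Let $J$ be the set of neighbors of $I\subseteq[k]$. By \Cref{eq:shared} for $g$, all but $\eps n$ points of $P\cap C_I(f)$ lie in $C_J(g)$. So \Cref{eq:sizes} gives $|I|/k-3\eps\leq|J|/k+\eps$. This means $|I|-|J|\leq4k\eps<1$, and hence $|J|\geq|I|$. By Hall's theorem the graph has a perfect matching. Reorder $g$ so that there are points $z_i\in C_i(f)\cap C_i(g)$ for all $i$.

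\subparagraph*{Ordering the Other Edges.}
Apply \Cref{lem:weights} with these points to both covers. We get the same coordinates $\lambda$, with weights $w$ for $f$ and $w'$ for $g$. Put $\rho_i=w_i'/w_i$. Suppose that $x\in C_i(f)\cap C_j(g)$ with $i\neq j$. By part (ii), both $\lambda_i(x)$ and $\lambda_j(x)$ are positive, and
\[
\frac{\lambda_i(x)}{w_i}>\frac{\lambda_j(x)}{w_j},\qquad
\frac{\lambda_j(x)}{w'_j}>\frac{\lambda_i(x)}{w'_i}.
\]
Multiplying the two inequalities yields $\rho_j<\rho_i$.

\subparagraph*{Counting the Points that Move.}
Fix $i$, and now let $J=\{j\mid\rho_j<\rho_i\}$. The sets $C_J(f)$ and $C_i(f)\setminus C_i(g)$ are disjoint. By the previous step, if a point of either set lies in a private region of $g$, then it lies in $C_J(g)$. With \Cref{eq:shared} we obtain
\[
|P\cap C_J(f)|+\bigl|P\cap\bigl(C_i(f)\setminus C_i(g)\bigr)\bigr|-\eps n\leq|P\cap C_J(g)|.
\]
By \Cref{eq:sizes}, $|P\cap C_J(g)|-|P\cap C_J(f)|\leq3\eps n$, and the claim follows.
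\end{proof}

The exceptional points in \Cref{eq:aligned} depend on $g$, and there may be many tight covers. The following lemma provides groups that work for all of them at once.

\begin{lemma}\label{lem:groups}
Given $P$ and one tight cover $f$, we can compute in time $d^{O(d)}n$ a family $\Sigma$ of disjoint $k$-point groups of $P$ such that
\begin{enumerate}
\item[(i)] the groups contain at least $4n/5$ points in total, and
\item[(ii)] every halfspace of every tight cover for $P$ meets every group of $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P_i=P\cap C_i(f)$. By \Cref{eq:sizes}, $|P_i|\geq(1/k-2\eps)n\geq4n/(5k)$.

\subparagraph*{The Construction.}
Use Fact~\ref{F:deep} to find a point $z_i$ whose depth with respect to $P_i$ is at least
\begin{equation}\label{eq:deep}
\frac{|P_i|}{2k}\geq\frac{2n}{5k^2}>4\eps n.
\end{equation}
For $j\neq i$, the halfspace $\{f_j>0\}$ misses $P_i$, so it misses $z_i$. Thus $z_i\in C_i(f)$. By \Cref{lem:weights}, these points define barycentric coordinates $\lambda$, and $\lambda_i$ is positive on $P_i$.

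Let $b=\lfloor4\eps n\rfloor$. For each ordered pair $(i,j)$ with $i\neq j$, mark the $b$ points $p\in P_i$ with the largest ratios $\lambda_j(p)/\lambda_i(p)$, breaking ties arbitrarily. This takes linear time per pair~\cite{BFPRT73}. The number of points of $P_i$ that receive no mark is at least
\[
\left(\frac1k-2\eps-4(k-1)\eps\right)n\geq\left(\frac1k-4k\eps\right)n=\frac{4n}{5k}.
\]
Form $\lceil4n/(5k)\rceil$ disjoint groups, each with one unmarked point from every $P_i$. Property (i) and the time bound follow.

\subparagraph*{The Coordinates Fit Every Tight Cover.}
Let $g$ be any tight cover, reordered as in \Cref{lem:unique}. For $j\neq i$, the halfspace $\{g_j>0\}$ is disjoint from $C_i(g)$. By \Cref{eq:aligned} it contains at most $4\eps n$ points of $P_i$, and by \Cref{eq:deep} it misses $z_i$. Hence $z_i\in C_i(g)$ for all $i$. So \Cref{lem:weights} applies to $g$ with the coordinates $\lambda$ that we have already chosen. Let $w$ be the resulting weights.

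\subparagraph*{Unmarked Points Are Never Lost.}
Let $p\in P_i$ be unmarked. We claim that $g_i(p)>0$, which implies property (ii). Otherwise, by \Cref{lem:weights}(i), the index $i$ is not a maximizer at $p$. So there is $j\neq i$ with
\[
\frac{\lambda_j(p)}{\lambda_i(p)}>\frac{w_j}{w_i}.
\]
The $b$ points marked for the pair $(i,j)$ satisfy the same inequality. Together with $p$, they are $b+1>4\eps n$ points of $P_i$ at which $i$ is not a maximizer. By \Cref{lem:weights}(ii), none of them lies in $C_i(g)$. This contradicts \Cref{eq:aligned}.
\end{proof}

\subsubsection{Main Algorithm}

\begin{theorem}\label{thm:main}
A centerpoint of any multiset of $n$ points in $\R^d$ can be computed deterministically in time $d^{O(d)}n$.
\end{theorem}
\begin{proof}
Call a halfspace $H$ \emph{small on} a multiset $A$ if $|H\cap A|\leq(1/k+\eta/2)|A|$. If $A$ is an $(\eta/2)$-approximation of a multiset $P'$, then the definitions give two properties.
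\begin{enumerate}
\item[(a)] Every halfspace that is light for $P'$ is small on $A$.
\item[(b)] Let $g$ be a cover. If each $g_i$ is nonpositive on $A\setminus H_i$ for some halfspace $H_i$ that is small on $A$, then $g$ is tight for $P'$.
\end{enumerate}
For (b), note that $\{g_i>0\}\cap A\subseteq H_i\cap A$, so $\{g_i>0\}$ is itself small on $A$.

\subparagraph*{The Pruning Phase.}
Let $P_0$ be the input. For $t=0,1,\ldots$ do the following.
\begin{enumerate}
\item If $P_t$ is empty, let $c^*$ be the origin and stop.
\item Compute an $(\eta/2)$-approximation $A_t$ of $P_t$. Apply Fact~\ref{F:helly} to the polytopes $\conv(A_t\setminus H)$, where $H$ ranges over the halfspaces that are small on $A_t$.
\item If they have a common point, call it $c^*$ and stop.
\item Otherwise we obtain a cover, which is tight for $P_t$ by (b). Compute the groups $\Sigma_t$ of \Cref{lem:groups}, and delete their points from $P_t$ to obtain $P_{t+1}$.
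\end{enumerate}
Since $|P_t|\leq n/5^t$, the process stops in some round $T\leq1+\log_5n$.

The point $c^*$ lies in no halfspace that is light for $P_T$. Indeed, if $P_T$ is empty, no halfspace is light. Otherwise, every light $H$ is small on $A_T$ by (a), and so $c^*$ lies in $\conv(A_T\setminus H)$, which is disjoint from $H$.

\subparagraph*{The Final Linear Program.}
To treat all rounds alike, redefine $A_T=\emptyset$, on which every halfspace is small, and let $\Sigma_T$ consist of the single set $\{c^*\}$. For $0\leq t\leq T$, put $Q_t=A_0\cup\dots\cup A_t$. Let $\mathcal H_t$ be the family of halfspaces that are small on each of $A_0,\ldots,A_t$. The \emph{polytopes of level $t$} are
\begin{equation}\label{eq:polytopes}
\conv\bigl((Q_t\setminus H)\cup\sigma\bigr),\qquad H\in\mathcal H_t,\quad\sigma\in\Sigma_t.
\end{equation}
The algorithm uses Fact~\ref{F:helly} to find a point $c$ in all polytopes of all levels, and outputs $c$.

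\subparagraph*{Showing that $c$ Exists.}
Suppose that there is no common point. Then there are a cover $g$ and polytopes $K_1,\ldots,K_k$ of the form~\eqref{eq:polytopes} with $g_i\leq0$ on $K_i$. Let $t$ be the lowest of their levels, say the level of $K_1$.

If $t=T$, then every $K_i$ contains $c^*$. So $g_i(c^*)\leq0$ for all $i$, which contradicts $\sum_ig_i\equiv1$.

Now let $t<T$. Each $K_i$ has level at least $t$, so it contains $A_t\setminus H_i$ for a halfspace $H_i$ that is small on $A_t$. By (b), $g$ is tight for $P_t$. By \Cref{lem:groups}(ii), the halfspace $\{g_1>0\}$ meets every group of $\Sigma_t$. But $K_1$ contains one of these groups, and $g_1\leq0$ on $K_1$. This is again a contradiction.

\subparagraph*{Showing that $c$ Is a Centerpoint.}
Suppose that a halfspace $H$ contains $c$ and is light for $P_0$. We show by induction that it is light for all of $P_0,\ldots,P_T$.

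Assume that $H$ is light for $P_0,\ldots,P_t$. Then $H\in\mathcal H_t$ by (a). For every $\sigma\in\Sigma_t$, the point $c\in H$ lies in $\conv((Q_t\setminus H)\cup\sigma)$. Hence $H$ meets $(Q_t\setminus H)\cup\sigma$, which means that it meets $\sigma$. If $t<T$, each such group has $k$ points, so $\phi_\sigma(H)\geq0$ and
\[
\phi_{P_{t+1}}(H)=\phi_{P_t}(H)-\sum_{\sigma\in\Sigma_t}\phi_\sigma(H)\leq\phi_{P_t}(H)<0.
\]
This completes the induction. For $t=T$, the same argument shows that $H$ meets $\{c^*\}$. So $c^*$ lies in a halfspace that is light for $P_T$, which we have excluded.

\subparagraph*{Running Time.}
By Facts~\ref{F:traces}--\ref{F:helly} and \Cref{lem:groups}, a round with $P_t\neq\emptyset$ takes time $d^{O(d)}|P_t|$. These costs sum to $d^{O(d)}n$.

We have $|Q_t|\leq(t+1)d^{O(1)}$ and $|\Sigma_t|\leq5^{1-t}n$ for all $t\leq T$. Both the polytope~\eqref{eq:polytopes} and the condition $H\in\mathcal H_t$ depend on $H$ only through $Q_t\cap H$. By Fact~\ref{F:traces}, each $\sigma\in\Sigma_t$ thus gives $((t+1)d)^{O(d)}$ polytopes. As in the proof of Fact~\ref{F:helly}, we convert each of them into inequalities in time $((t+1)d)^{O(d)}$. So the total number of inequalities, and the time to list them, are at most
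\[
\sum_{t\geq0}5^{1-t}n\,\bigl((t+1)d\bigr)^{O(d)}=d^{O(d)}n.
\]
Here we used that $\max_{t\geq0}2^{-t}(t+1)^{O(d)}=d^{O(d)}$. The linear program has $d$ variables, so solving it multiplies this bound by another factor $d^{O(d)}$.
\end{proof}

\subsection{Affine Degeneracy Hardness above the Threshold}\label{sec:threshold}
Both reductions use the vectors $u_j=e_{j+1}$ for $j\in[d-1]$ and $u_d=-(e_2+\dots+e_d)$, where $e_1,\ldots,e_d$ is the standard basis. They span $e_1^\perp$, and up to scaling their only linear relation is $u_1+\dots+u_d=0$. From now on we compute depth with closed halfspaces.

\begin{theorem}\label{thm:threshold}
Fix $d\geq2$ and a rational $\beta\in(1/k,1)$. From $m\geq d$ points of $\Z^{d-1}$ we can construct, with $O(m)$ arithmetic operations, a multiset $P$ of $n=O(m)$ points of $\R^d$ with the following property. Some point has depth at least $\beta n$ in $P$ if and only if no $d$ of the given points lie on a hyperplane of $\R^{d-1}$.
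\end{theorem}
\begin{proof}
Append a coordinate $1$ to each input point to get $x_1,\ldots,x_m\in\Z^d$. The input is degenerate if and only if some $d$ of these vectors are linearly dependent.

\subparagraph*{Choosing the Shift Direction.}
If $N$ bounds the absolute values of the entries, then $\Delta=d!\,N^d$ bounds those of all minors. By Cramer's rule, the space orthogonal to $d$ dependent vectors has a basis of integer vectors $a$ with $\|a\|_\infty\leq\Delta$. No such $a$ is orthogonal to $v=(1,\Delta+1,\ldots,(\Delta+1)^{d-1})$, because its last nonzero entry dominates the inner product.

Apply to all $x_i$ the unimodular map that sends $v$ to $e_1$ and fixes $e_2,\ldots,e_d$, and recompute $N$ and $\Delta$. Now $e_1$ lies outside the span of any $d$ dependent vectors. So such vectors have a common integer normal $a$ with $\|a\|_\infty\leq\Delta$ and $a_1\geq1$.

\subparagraph*{The Construction.}
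Let $\gamma=1/(2d\Delta)$. Define $v_0=e_1$ and $v_j=-e_1+\gamma u_j$ for $j\in[d]$. These are the vertices of a simplex with the origin in its interior. For integers $L\geq0$ and $M\geq m+d$, let $P$ consist of
\begin{itemize}
\item the pair $x_i-\gamma e_1$, $-x_i-\gamma e_1$ for each $i\in[m]$,
\item $L$ copies of each of $v_0,\ldots,v_d$, and
\item $M$ copies of the origin.
\end{itemize}
Then $n=2m+kL+M$. Put $\tau=L+M+m-d+1$.

Start with $M=m+d$. Since $\beta k>1$, some $L=O(m)$ makes $\tau-\beta n$ negative. Now increase $M$ until this quantity is nonnegative. Each increment adds $1-\beta\in(0,1)$, so we end with $M=O(m)$ and $\tau=\lceil\beta n\rceil$.

\subparagraph*{Excluding All Points but the Origin.}
Let $c\neq0$, and let $\lambda$ denote barycentric coordinates with respect to $v_0,\ldots,v_d$. For some $j$ we have $\lambda_j(c)>\lambda_j(0)>0$. The halfspace $\{\lambda_j\geq\lambda_j(c)\}$ misses the origin and all vertices other than $v_j$. So $c$ has depth at most $L+2m<\tau$.

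\subparagraph*{The Depth of the Origin.}
For $a\neq0$, consider the halfspace $H_a=\{x\mid\langle a,x\rangle\geq0\}$. It misses both points of the $i$-th pair if and only if $|\langle a,x_i\rangle|<\gamma a_1$.

If the input is degenerate, take the integer normal $a$ from above. Then $H_a$ misses $d$ of the pairs. It contains at most one point of every other pair, because the two inner products sum to $-2\gamma a_1<0$. It also misses $v_1,\ldots,v_d$, because $\langle a,v_j\rangle\leq-1+\gamma d\Delta<0$. So the origin has depth at most $L+M+m-d<\tau$.

If the input is not degenerate, suppose that some $H_a$ misses $d$ pairs. Let $X$ be the matrix whose rows are the corresponding vectors $x_i$. Its determinant is a nonzero integer, so the entries of $X^{-1}$ are at most $\Delta$ in absolute value. This gives the contradiction
\[
\|a\|_\infty\leq d\Delta\|Xa\|_\infty\leq d\Delta\gamma\|a\|_\infty=\tfrac12\|a\|_\infty.
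\]
Thus every $H_a$ meets at least $m-d+1$ pairs. It also contains the origin and a vertex of the simplex. So the origin has depth at least $\tau$.
\end{proof}

\subsection{NP-Hardness of Recognizing Tverberg Points}\label{sec:tverberg}

\begin{theorem}\label{thm:tverberg}
For every fixed $d\geq3$, \TT on rational inputs is NP-complete. This holds even if no $d+1$ points of $P\cup\{c\}$ lie on a hyperplane.
\end{theorem}
\begin{proof}
A partition can be verified by linear programming, so the problem is in NP. Take an instance of \NM and add $d-3$ lists of zeros. Denote the entries by $a_{i,j}$, where $i\in[r]$ and $j\in[d]$.

\subparagraph*{The Construction.}
Let $c$ be the origin. Let $P$ consist of $r$ copies of $e_1$ and the $dr$ points
\[
p_{i,j}=(k\,a_{i,j}-1)\,e_1+u_j.
\]
So the $j$-th list lies on the line $u_j+\R e_1$, and $|P|=kr$.

\subparagraph*{Parts that Contain the Origin.}
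Suppose that the origin is a convex combination of the points of $S\subseteq P$. Projecting along $e_1$ shows that all $d$ lines carry the same total coefficient $\theta$. We have $\theta>0$, since otherwise the combination would equal $e_1$. So $S$ meets every line.

Now let $S$ have exactly one point on each line, and let $s$ be the sum of the corresponding entries. If the copies of $e_1$ carry the coefficient $\theta'\geq0$, the first coordinate of the combination is $\theta(ks-d)+\theta'$. Since $s$ is an integer, $ks-d$ is nonzero, and it is negative exactly when $s\leq0$. Hence $0\in\conv(S)$ if and only if $s\leq0$ and $S$ contains a copy of $e_1$. In particular, no $d$ points of $P$ have the origin in their convex hull.

\subparagraph*{Equivalence of the Instances.}
If $P$ splits into $r$ parts whose hulls contain the origin, then each part has exactly one point on each line. The $r$ sums are nonpositive and add up to $0$, so they all vanish. This solves the matching instance. Conversely, a solution of the matching instance gives $r$ sets of $d$ points with $s=0$. Adding a copy of $e_1$ to each gives the required partition.

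\subparagraph*{Reaching General Position.}
Let $N$ bound the absolute values of the coordinates in $P$, and let $\gamma=(2dN)^{-d}$. Consider the point nearest to the origin in the hull of at most $d$ points of $P$. It lies in the relative interior of a simplex with vertices $q_0,\ldots,q_\ell\in P$, where $\ell<d$. Its squared norm is therefore the Gram determinant of $q_0,\ldots,q_\ell$ divided by that of $q_1-q_0,\ldots,q_\ell-q_0$. The first is a positive integer. By Hadamard's inequality, the second is at most $(4dN^2)^{d-1}$. So the hull has distance at least $\gamma$ from the origin.

Move all points continuously, each by less than $\gamma$. The origin never enters the hull of $d$ points. So for any $d+1$ points, it stays either in the interior of their hull or outside their hull. By Carath\'eodory's theorem, the answer to \TT does not change.

Finally, process the points one by one, and replace $p$ by $p+(t,t^2,\ldots,t^d)$ with $0<t<\gamma/d$. Choose $t$ so that the new point avoids the affine hull of every set of at most $d$ points among the origin and the points already processed. The curve meets each hyperplane at most $d$ times, so trying $O(n^d)$ equally spaced values of $t$ suffices. This gives an equivalent instance in general position in polynomial time.
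\end{proof}

\end{document}
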